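# The Tits alternative for the three-dimensional tame automorphism group over an arbitrary field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lamy and Przytycki proved the Tits alternative for $\mathrm{Tame}(k^3)$ in characteristic zero. We prove it for finitely generated subgroups over every field. We determine exactly the fields over which it holds for all subgroups, and over these fields we make it uniform. On the way we show that the Nagata automorphism is wild in every characteristic, including 2, 3 and 5.

## 1. Introduction

Let $k$ be a field and $T=\mathrm{Tame}(k^3)$. Write $F_2$ for the free group of rank two.

**Previous results.** In characteristic zero the following were known.

- The Nagata automorphism is wild (Shestakov–Umirbaev [SU]), and so is its second component (Umirbaev–Yu [UY]).
- $T$ is an amalgam of explicit subgroups (Wright [Wr], Lamy [La]).
- $T$ acts on a two-dimensional CAT(0) complex $X$ of valuations (Lamy–Przytycki [LP1]).
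- Every subgroup of $T$ is virtually solvable or contains $F_2$ (Lamy–Przytycki [LP2]).

In 2026 Kuroda [Ku] extended the Shestakov–Umirbaev reduction theory, and the wildness of the Nagata automorphism, to characteristic $p\ge7$. To my knowledge, wildness was open for $p=2,3,5$, and the Tits alternative was open for every $p>0$.

The proof in [LP2] needs characteristic zero for the amalgam, and again for its classification of almost flat diagrams. For instance, [LP2, Lemma 4.2] fails in characteristic $p$, because $x^q+y^q=(x+y)^q$ for $q=p^r$.

**Theorem A.** *Let $k$ be any field.*

1. *Every finitely generated subgroup of $T$ is virtually solvable or contains $F_2$.*
2. *Suppose that $\operatorname{char}k=0$, or that $\operatorname{char}k=p$ and $k\cap\overline{\mathbb F}_p$ is finite. Then there is $N=N(k)$ such that every subgroup of $T$ contains $F_2$ or has a solvable subgroup of index and derived length at most $N$.*
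3. *Over every other field, $T$ has a subgroup that is not virtually solvable and contains no $F_2$.*

The proof rests on two further results. The groups $A,B,H,K$ are defined in §2, and $X$ in §5.

**Theorem B.** *Over every field:*

1. *$T$ is the amalgam of $A,B,H,K$ along their pairwise intersections.*
2. *The second component $x_2+x_3(x_1x_3+x_2^2)$ of the Nagata automorphism is not a component of any tame automorphism.*
3. *$X$ is CAT(0).*

**Theorem C.** *Let $(g_n)$ be a symmetric, finitely supported random walk on a subgroup $G$ of $\mathrm{Bir}(\mathbb P^3_k)$. If $\lim\frac1n\mathbb E\log\deg g_n>0$, then $G$ contains $F_2$.*

**Method.** We use neither Shestakov–Umirbaev theory nor disc diagrams. Theorem B comes from peak reduction, in Whitehead's sense, for a function modelled on the Sarkisov degree. Its local step was suggested by convexity in geometric invariant theory and by the Shokurov–Kollár connectedness theorem. Theorem C adapts Xie's recursive inequalities [Xie] to random products. We deduce that a group without $F_2$ has zero drift in $X$, and then apply a theorem of Izeki [Iz].

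## 2. Degree functions

Put $R=k[x_1,x_2,x_3]$ and $S=k[x_2,x_3]$. We regard $g\in T$ as an algebra automorphism of $R$, given by the coordinate system $gx=(gx_1,gx_2,gx_3)$. We use these subgroups.

- $A$ is the affine group.
- $H=\{(a_1x_1+P_1(x_2,x_3),\ a_2x_2+P_2(x_3),\ a_3x_3+b)\}$.
- $B'$ consists of the automorphisms $(ax_1+P,f_2,f_3)$ with $P,f_2,f_3\in S$. Its subgroup $B$ has $f_2,f_3$ affine.
- $K'$ consists of the automorphisms $(f_1,f_2,ax_3+b)$ with $f_1,f_2$ affine in $x_1,x_2$ over $k[x_3]$. Its subgroup $K$ has linear part in $\mathrm{GL}_2(k)$.
- $C$ is the stabiliser of $k[x_3]$ in $T$.

The theorems of Jung–van der Kulk and of Nagao [Se, II.1.6] give, over any field,
$$B'=B*_{B\cap H}H,\qquad K'=K*_{K\cap H}(K'\cap H).\tag{2.1}$$

For a coordinate system $y$ and $\xi\in\mathbb R^3$, let $\deg_{y,\xi}$ be the degree for which $y_i$ has weight $\xi_i$. Put $|\xi|=\xi_1+\xi_2+\xi_3$. The group acts by $g\cdot\deg_{y,\xi}=\deg_{gy,\xi}$.

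A degree function with nonnegative weights determines them up to order. Indeed, if $\deg_{y,\beta}=\deg_{x,\alpha}$, independence of the linear parts of the $y_i$ gives $\beta_i\ge\alpha_{\tau(i)}$ for some permutation $\tau$, and the situation is symmetric.

Let $\Delta=\{\alpha_1\ge\alpha_2\ge\alpha_3\ge0,\ |\alpha|=1\}$, and let $G_\alpha$ be the stabiliser of $\deg_{x,\alpha}$. The set
$$F(g)=\{\alpha\in\Delta:g\in G_\alpha\}=\{\alpha\in\Delta:\deg_{x,\alpha}(g^{\pm1}x_i)\le\alpha_i\text{ for all }i\}$$
is a compact convex polygon. These inequalities show that $G_{(1,0,0)}=B'$ and $G_{(1/2,1/2,0)}=K'$. Every other $G_\alpha$ lies in

- $A$ if $\alpha_1=\alpha_2=\alpha_3$;
- $B$ if $\alpha_1>\alpha_2=\alpha_3$;
- $K$ if $\alpha_1=\alpha_2>\alpha_3$;
- $H$ if $\alpha_1>\alpha_2>\alpha_3$.

Moreover,
$$G_\beta\subset G_\alpha\quad\text{for all }\beta\in\Delta\text{ close to }\alpha.\tag{2.2}$$
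If $\alpha_3>0$, this holds because only finitely many monomials matter. If $\alpha_2>\alpha_3=0$, it holds because $\beta_2>\beta_3$ and $\lfloor\beta_1/\beta_2\rfloor\le\lfloor\alpha_1/\alpha_2\rfloor$. If $\alpha=(1,0,0)$, it holds because $\beta_1>\beta_2$.

## 3. The local lemma

Fix $\alpha\in\Delta$ and $0\ne P\in R$. Grade $R$ by $\alpha$. Let $\bar P$ be the top homogeneous part of $P$, let $d$ be its degree, and put $\delta=d/|\alpha|$. We keep the factor $|\alpha|=1$ so that formulas are homogeneous.

A *frame* is a coordinate system $y=gx$, with $g\in G_\alpha$ and each $y_i$ homogeneous. Let $\xi\notin\mathbb R\alpha$, with $\xi_i\ge0$ whenever $\alpha_i=0$. The *direction* $[y,\xi]$ is the germ at $\varepsilon=0^+$ of the unparametrised arc of projective classes of $\deg_{y,\alpha+\varepsilon\xi}$. For small $\varepsilon>0$,
$$\deg_{y,\alpha+\varepsilon\xi}P-\delta|\alpha+\varepsilon\xi|=\varepsilon\varphi,\qquad\text{where }\varphi=\deg_{y,\xi}\bar P-\delta|\xi|.$$
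The slope $\varphi$ is convex in $\xi$ and is unchanged by adding multiples of $\alpha$ to $\xi$. Its sign depends only on the direction. A direction *descends* if $\varphi<0$. Two directions are *adjacent* if they can be written with the same frame.

**Lemma 3.1.** *If $\varphi(u)<0$ and $\varphi(w)\le0$, there is a sequence $u=u_0,\dots,u_r=w$ of successively adjacent directions in which $u_0,\dots,u_{r-1}$ descend.*

The existence of $u$ forces $\delta>0$. We use the following observation.

*Convexity principle.* Let $\Lambda$ be a connected graph of directions that is a union of *lines* $\lambda\mapsto[y,\xi(\lambda)]$, with $y$ fixed and $\xi$ affine. Suppose that $\varphi$ is convex along every path without backtracking. Then the lemma holds for $u,w\in\Lambda$: take the points where such a path from $u$ to $w$ changes line.

It also holds if $u$ or $w$ is an *end*, that is, the limit direction of an infinite line. If $u$ is an end, replace it by a descending point on its line. If $w$ is an end, then $\varphi$ is convex on a ray from $u$ to $w$ and its final slope is $\le0$. So it stays negative on that ray.

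### Case 1: $\alpha_3>0$ and $\alpha_1<\alpha_2+\alpha_3$

Every monomial of degree $\alpha_1$ or $\alpha_2$ is a variable or a power of $x_3$. At most one integer $m\ge2$ has $m\alpha_3\in\{\alpha_1,\alpha_2\}$. If there is none, put $m=1$. Let $z=x_3^m$ and $W=\langle x_1,x_2,z\rangle$. Up to scaling, frames correspond to homogeneous bases of $W$, which must contain $z$ if $m\ge2$.

The pair $(y,\xi)$ defines a graded real filtration $\mathcal F$ of $W$ with weights $(\xi_1,\xi_2,m\xi_3)$. This filtration determines the direction, since $R=\bigoplus_{i<m}x_3^i\operatorname{Sym}W$. Write $\bar P=\sum x_3^iP_i$ accordingly. Then
$$\varphi=\max_i\Big(\deg_{\mathcal F}P_i+\tfrac im\deg_{\mathcal F}z\Big)+\delta\big(1-\tfrac1m\big)\deg_{\mathcal F}z-\delta\operatorname{tr}\mathcal F,$$
where $\operatorname{tr}\mathcal F$ is the sum of the weights. This expression is convex in the weights of any fixed homogeneous basis of $W$.

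The filtrations of $u$ and $w$ have a common adapted homogeneous basis. Interpolate their weights linearly, and cut the segment where the order of the weights changes. Each piece is adapted to one graded flag, and every graded flag has an adapted homogeneous basis containing $z$. The cut points give the required sequence.

### Case 2: $\alpha_3=0$

Suppose first that $\alpha_2>0$. Frames are related by products of the following changes:

- scalings and affine changes of $y_3$;
- substitutions $y_1\mapsto y_1-\sigma(y_3)y_2^m$, if $m=\alpha_1/\alpha_2$ is an integer;
- the exchange of $y_1$ and $y_2$, if $m=1$.

A substitution does not change $[y,(-\lambda,0,1)]$ for $\lambda\le-\deg\sigma$. So these lines form a connected graph $\Lambda$. All remaining directions are ends.

Two germs of edges at a point of $\Lambda$ either lie on a common line, or are the germs of increasing $\lambda$ for two frames $y$ and $(y_1-M,y_2,y_3)$. Here $M$ is a nonzero scalar multiple of $y_2^my_3^{-\lambda}$. In the second situation, let $a,a'$ be the multiplicities of $y_1$ and $y_1-M$ in the $\xi$-top part of $\bar P$. The outgoing slopes of $\varphi$ are $\delta-a$ and $\delta-a'$. Their sum is nonnegative, since $a+a'\le d/\alpha_1\le2\delta$. The convexity principle applies.

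Now let $\alpha=(1,0,0)$. All directions lie on the lines $[y,(0,1-\lambda,\lambda)]$, $0\le\lambda\le1$, where $(y_2,y_3)$ is any coordinate system of $S$. Their union is connected by the Jung–van der Kulk theorem, and there is only one germ at an endpoint of a line.

Up to exchanging $y_2$ and $y_3$, two germs not on a common line occur only where $\xi_2=m\xi_3$ with $m\ge2$. They are the germs of increasing $\lambda$ for the frames with second coordinates $y_2$ and $y_2-cy_3^m$. Let $a,a'$ be the multiplicities of these two coordinates in the $\xi$-top part of $\bar P$. The outgoing slopes are at least $ma'-a$ and $ma-a'$. Again their sum is nonnegative.

### Case 3: $\alpha_3>0$ and $\alpha_1\ge\alpha_2+\alpha_3$

The following description of directions needs only $\alpha_1>\alpha_2$ and $\alpha_3>0$.

Let $V$ be the degree $\alpha_1$ part of $S$. Up to scaling, a frame consists of some $x_1-\sigma$, with $\sigma\in V$, and a homogeneous coordinate system of $S$. The possible homogeneous coordinates $c$ of $S$ are $x_2$ and $x_3$, together with all $x_2-ax_3^r$ when $r=\alpha_2/\alpha_3$ is an integer.

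Let $[c,\sigma,\lambda]$ be the direction with $\xi$-weight $-\lambda$ on $x_1-\sigma$, weight $-1$ on $c$, and weight $0$ on a complementary coordinate. The choice of that coordinate does not matter. We have
$$[c,\sigma,\lambda]=[c,\sigma',\lambda]\quad\text{for }\lambda\le\operatorname{ord}_c(\sigma-\sigma').$$
For fixed $c$ these lines form a tree $\Lambda_c$. Adding multiples of $\alpha$ to $\xi$ shows that the only other directions are the ends $u_\infty$, with $\xi=(1,0,0)$, and $u_\sigma$, with $\xi=(-1,0,0)$. These are ends of every $\Lambda_c$.

Factor $\bar P=Q\prod_i(x_1-\rho_i)^{e_i}$, with $Q\in S$ and distinct $\rho_i$ in a splitting field $E$ over $\operatorname{Frac}S$. Since $2\alpha_1\ge|\alpha|$,
$$n:=\sum e_i\le d/\alpha_1\le2\delta.\tag{3.1}$$
Define the valuation $v_{c,\sigma,\lambda}\big(\sum Q_j(x_1-\sigma)^j\big)=\min_j(\operatorname{ord}_cQ_j+j\lambda)$. For any extension of $\operatorname{ord}_c$ to $E$, Gauss's lemma gives
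$$\varphi[c,\sigma,\lambda]=\delta(1+\lambda)-v_{c,\sigma,\lambda}(\bar P),$$
$$v_{c,\sigma,\lambda}(\bar P)=\operatorname{ord}_cQ+\sum e_i\min\{\lambda,\operatorname{ord}_c(\rho_i-\sigma)\}.\tag{3.2}$$

Where the lines of $\sigma$ and $\sigma'$ separate, the outgoing slopes are $\delta-a$ and $\delta-a'$. Here $a,a'$ count disjoint sets of roots with multiplicity. By (3.1), the convexity principle applies to each $\Lambda_c$.

If some end descends, we can therefore pass through it and are done. Now $\varphi(u_\infty)=n-\delta$, and $\varphi(u_\sigma)$ is $\delta$ minus the multiplicity of $\sigma$ as a root. So it remains to exclude this situation:

- $u=[c,\sigma,\lambda]$ and $w=[c',\sigma',\lambda']$, with $c\ne c'$;
- $n\ge\delta$, and no root in $V$ has multiplicity $>\delta$.

Put $\beta=\deg c$, $\beta'=\deg c'$ and $\gamma=\beta+\beta'-\alpha_2-\alpha_3$. After a homogeneous change of $x_2,x_3$, one of the following holds:

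- (i) $\{c,c'\}=\{x_2,x_3\}$ and $\gamma=0$;
- (ii) $\alpha_2=r\alpha_3$ with $r\ge2$, $\{c,c'\}=\{x_2,x_2-x_3^r\}$, and $\gamma=\alpha_2-\alpha_3$.

We will contradict the inequality
$$\beta\,\varphi[c,\sigma,\lambda]+\beta'\varphi[c',\sigma',\lambda']<0.\tag{3.3}$$

**(a) All $e_i\le\delta$.** Add an index $\infty$ with $e_\infty=2\delta-n\in[0,\delta]$. There are symmetric numbers $t_{ij}\ge0$ with $t_{ii}=0$ and $\sum_jt_{ij}=e_i$. To find them, place consecutive arcs of lengths $e_i$ on a circle of length $2\delta$, and match antipodal points. The unordered pairs have total weight $\delta$. Those not involving $\infty$ have total weight $n-\delta$.

For each prime $b$ of $S$, homogeneous or not, put
$$I_b=\operatorname{ord}_bQ+\sum_{i<j<\infty}t_{ij}\,\frac{\operatorname{ord}_b\operatorname{Norm}(\rho_i-\rho_j)}{[E:\operatorname{Frac}S]}.$$
Take $\tau\in S$ and $\mu\in\mathbb R$, and let $m_i=\min\{\mu,\operatorname{ord}_b(\rho_i-\tau)\}$. Then $m_i\le\mu$ and $m_i+m_j\le\mu+\operatorname{ord}_b(\rho_i-\rho_j)$. Sum these inequalities with the weights $t_{i\infty}$ and $t_{ij}$, and average over $\operatorname{Aut}(E/\operatorname{Frac}S)$. Formula (3.2), which holds for any prime, gives
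$$I_b\ge v_{b,\tau,\mu}(\bar P)-\delta\mu.$$
Taking $\mu=0$ shows that $I_b\ge0$ for all $b$. By (3.3), $\beta I_c+\beta'I_{c'}>\delta(\beta+\beta')$.

On the other hand, $\bar P$ is homogeneous, so $\deg\rho_i\le\alpha_1$ for any extension of $\deg$ to $E$. Hence
$$\sum_b(\deg b)I_b\le\deg Q+(n-\delta)\alpha_1=d-\delta\alpha_1=\delta(\alpha_2+\alpha_3).$$
This contradicts $\gamma\ge0$.

**(b) Some root $\rho\notin V$ has multiplicity $e>\delta$.** Put $n'=n-e<\delta$. No other root has multiplicity $e$, so $\rho$ is purely inseparable over $\operatorname{Frac}S$. Thus
$$\bar P=L^{e/q}N,\qquad L=Q_1x_1^q-Q_0,\qquad N(\rho)\ne0,$$
where $L\in R$ is homogeneous and irreducible, and $q$ is $1$ or a power of the characteristic. Put
$$\ell=\operatorname{ord}_c(\rho-\sigma),\qquad\eta=\tfrac1q\operatorname{ord}_cQ_1,\qquad\kappa=\tfrac1q\deg Q_1.$$
Define $\ell',\eta'$ likewise using $c',\sigma'$. Set $\kappa'=\kappa-\beta\eta-\beta'\eta'\ge0$ and $\Theta=\beta\ell+\beta'\ell'$.

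By (3.2), $\varphi[c,\sigma,\cdot]$ decreases up to $\ell$ and then increases. So we may take $\lambda=\ell$ and $\lambda'=\ell'$ in (3.3). We have
$$v_{c,\sigma,\ell}(\bar P)\le e(\ell+\eta)+\operatorname{ord}_cN(\rho).$$
The element $Q_1^{n'}N(\rho)^q$ of $S$ is nonzero and has degree $q(\deg N+n'\kappa)$. Therefore
$$\beta\operatorname{ord}_cN(\rho)+\beta'\operatorname{ord}_{c'}N(\rho)\le\deg N+n'\kappa'.$$
Substitute these bounds in (3.3), and use $\deg N=\delta|\alpha|-e(\alpha_1+\kappa)$. The result is
$$(e-\delta)(\Theta-\alpha_1)>(e-n')\kappa'+\delta\gamma.\tag{3.4}$$
Also $q(\ell+\eta)=\operatorname{ord}_cL(\sigma)$, and likewise for $c'$. Thus
$$\beta(\ell+\eta)\le\alpha_1+\kappa,\qquad\beta'(\ell'+\eta')\le\alpha_1+\kappa.\tag{3.5}$$

If $\eta>0$, then $\ell=-\eta$, and (3.5) gives $\Theta\le\alpha_1+\kappa'$. This contradicts (3.4), since $n'<\delta$. So $\eta=0$, and similarly $\eta'=0$. Hence $\kappa'=\kappa$.

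*Suppose $q=1$.* Then $Q_1$ is nonconstant, because $\rho\notin V$. By (3.4) and (3.5),
$$\delta(\alpha_1+2\kappa+\gamma)<e(\alpha_1+\kappa)+n'\kappa.$$
From $e(\alpha_1+\kappa)\le\delta|\alpha|$ we get $\kappa<\alpha_2+\alpha_3\le\alpha_1$. So $n'\kappa\le\deg N$, and the right side is at most $\delta|\alpha|$. It follows that $2\kappa+\gamma<\alpha_2+\alpha_3$.

In case (i), $x_3\nmid Q_1$, so $\kappa\ge\alpha_2$. In case (ii), $\kappa\ge\alpha_3$. Both are contradictions.

*Suppose $q>1$.* By (3.1), $e-n'\ge2(e-\delta)$ and $\delta\ge e-\delta$. So (3.4) gives
$$\Theta>\alpha_1+2\kappa+\gamma.\tag{3.6}$$
If $V=0$, then $\sigma=\sigma'=0$ and $\Theta\le\frac1q\deg Q_0=\alpha_1+\kappa$, which is impossible. So $V\ne0$.

The element $f=Q_0/Q_1=\rho^q$ is not a $p$-th power in $\operatorname{Frac}S$. Hence $Df\ne0$ for some $D$ which is $\partial_2$, $\partial_3$, or a derivation of $k$ applied to coefficients. In case (ii), $\alpha_1/\alpha_3$ is an integer because $V\ne0$. Euler's identity then reads $rx_2\partial_2f+x_3\partial_3f=0$, so in that case we may assume $D\ne\partial_3$.

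The polynomial $Q_1^2Df=Q_1^2D(f-\sigma^q)$ has degree $q(\alpha_1+2\kappa)$, reduced by $\alpha_i$ if $D=\partial_i$. Its order at $c$ is at least $q\ell$ if $Dc=0$, and at least $q\ell-1$ otherwise. The same holds at $c'$.

In case (i), and for a derivation of $k$, comparing degrees gives $\Theta\le\alpha_1+2\kappa$. In case (ii) with $D=\partial_2$, it gives
$$\Theta\le\alpha_1+2\kappa+\alpha_2/q\le\alpha_1+2\kappa+\gamma.$$
Both contradict (3.6). This proves Lemma 3.1. ∎

## 4. Peak reduction

Let $\tilde T$ be the amalgam of $A,B,H,K$ along their pairwise intersections, and let $\pi:\tilde T\to T$ be the natural surjection. Each $G_\alpha$ lifts to $\tilde T$; for $B'$ and $K'$ we use (2.1).

The lift of $g$ does not depend on $\alpha\in F(g)$. Indeed, suppose that $F(g)$ contains $(1,0,0)$ and another point. By convexity it contains points close to $(1,0,0)$, so $g\in B\cup H$. At $(1/2,1/2,0)$ we similarly get $g\in K\cup H$. We identify each $G_\alpha$ with its lift.

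Let $\tilde X=(\tilde T\times\Delta)/\!\sim$, where $(g,\alpha)\sim(g',\alpha)$ if $g^{-1}g'\in G_\alpha$. The images of the sets $\{g\}\times\Delta$ are the *chambers*. A *path* is a finite concatenation of straight segments in chambers. Any two points are joined by a path, since the $G_\alpha$ generate $\tilde T$.

For $0\ne P\in R$, put
$$h(g,\alpha)=\deg_{\pi(g)x,\alpha}P.$$
This function is convex on each chamber. The *height* of a path is the maximum of $h$ on it.

**Proposition 4.1.** *If $h(a)\le h(b)$, some path from $a$ to $b$ has height $h(b)$.*

*Proof.* We first show that there is a path of least height. For a fixed sequence of chambers, the least height is the maximum of $h(a)$, $h(b)$, and the minima of $h$ on the intersections of consecutive chambers.

Each such minimum has the form $\min_{\alpha\in F(g)}\deg_{x,\alpha}P'$. It depends only on the supports of $P'$ and of the six polynomials $g^{\pm1}x_i$. Order finite subsets of $\mathbb N^3$ by domination: each element of the smaller set lies below some element of the larger. The minimum is nondecreasing in each of the seven supports.

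By the lemmas of Dickson and Higman [Hi], any infinite sequence of such seven-tuples has a term dominated by a later one. So the possible minima form a well-ordered set, and a path of least height $t$ exists.

Suppose that $t>h(b)$. Let $U$ be the set of points joined to $a$ by a path of height $<t$. Call a point of our minimal path *accessible* if it lies in a chamber that meets $U$. By convexity, an accessible point with $h<t$ lies in $U$. By (2.2), the accessible parameters form a closed set. We show that this set is also open. Then $b\in U$, which contradicts the choice of $t$.

Let $z$ be accessible. If $h(z)<t$, then $z\in U$ and nearby points are accessible. So let $h(z)=t$. After translating, and changing $P$ accordingly, we may assume $z=(1,\alpha)$.

Points in the chambers through $z$ are determined by their degree functions, because the lifts of the stabilisers are compatible. For a frame $y$, each $\deg_{y,\beta}$ with $\beta\ge0$ near $\alpha$ and $|\beta|=1$ is such a point: reordering $\beta$ only permutes equal entries of $\alpha$. Segments in $\beta$ therefore give paths. Conversely, for $g\in G_\alpha$, replacing the $gx_i$ by their top homogeneous parts gives a frame and does not change $\deg_{gx,\beta}$ for $\beta$ near $\alpha$. So every germ of a segment at $z$ is a direction.

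A segment from $z$ to a point of $U$ gives a descending direction $u$ whose points lie in $U$. Each germ $w$ of our path at $z$ has $\varphi(w)\le0$. Apply Lemma 3.1, choose a point close to $z$ on each $u_i$, and join successive points in their common frames. By convexity, $h<t$ on this path, except possibly at its last point. Hence all points of $w$ close to $z$ are accessible. ∎

**Proof of Theorem B(1).** Take $P=x_1x_2x_3(x_1+x_2+x_3)$ and $b=(1,(\frac13,\frac13,\frac13))$. Frames at $b$ are linear, and any three factors of $P$ are independent. So for $\xi_1\ge\xi_2\ge\xi_3$, not all equal,
$$\varphi\ge2\xi_1+\xi_2+\xi_3-\tfrac43|\xi|>0.$$
Thus every path from $b$ of height $h(b)$ is constant. If $g\in\ker\pi$, then $h(gb)=h(b)$, so Proposition 4.1 gives $gb=b$. Hence $g\in A$, and $g=1$. ∎

**Proof of Theorem B(2).** Take $P=x_2+x_3(x_1x_3+x_2^2)$ and $b=(1,(\frac23,\frac13,0))$. Then $\delta=\frac23$. In the frame $(y_1,x_2,x_3)$ with $y_1=x_1-\sigma(x_3)x_2^2$,
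$$\bar P=x_3^2y_1+x_3(1+x_3\sigma)x_2^2.$$
For $\xi=(-\lambda,0,1)$ we get $\varphi\ge\max\{2-\lambda,1\}-\frac23(1-\lambda)>0$. For $\xi=(\pm1,0,0)$ we get $\varphi=\frac13$ and $\frac23$.

So every path from $b$ of height $h(b)$ is constant. By Proposition 4.1, $h\ge\frac23$ everywhere. If $P$ were a tame coordinate, $h$ would vanish somewhere. ∎

## 5. The complex $X$ is CAT(0)

Let $X$ be the set of functions $\deg_{y,\alpha}$ with $y$ tame, all $\alpha_i>0$, and $\alpha_1\alpha_2\alpha_3=1$. For fixed $y$ they form an *apartment*. We identify it with the Euclidean plane $t_1+t_2+t_3=0$ by $t_i=\log\alpha_i$.

The *walls* are the curves $\alpha_1=m_2\alpha_2+m_3\alpha_3$ with $m_i\in\mathbb N$, and their permutations. They form a locally finite family and make $X$ a 2-complex. Over any field, the quotient metric $d_X$ makes $X$ a complete length space [LP1, Lemme 4.1, Proposition 5.4, Lemme 5.8]. The chamber $\alpha_1\ge\alpha_2\ge\alpha_3$ in the apartment of $x$ is a strict fundamental domain.

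**Simple connectivity.** Use the CW topology, and lift this chamber to the universal cover. Each $g\in A\cup B\cup H\cup K$ has a nonempty connected fixed set in the chamber. So it has a unique lift that fixes the lift of that set. Any two elements of one of the four groups have a common fixed point in the chamber. By Theorem B(1), these lifts define an action of $T$. The orbit of the lifted chamber is then a section of the covering, so $X$ is simply connected. Compare [LP1, Proposition 6.3].

**Edges.** Consider two 2-cells meeting along an edge in the wall $\alpha_1=m_2\alpha_2+m_3\alpha_3$, up to permutation. The homogeneous coordinate changes at an interior point of the edge show that there are two possibilities.

- The cells lie on opposite sides of the wall in one apartment.
- They lie on the side $\alpha_1\le m_2\alpha_2+m_3\alpha_3$ in the apartments of $y$ and $(y_1-M,y_2,y_3)$, where $M=cy_2^{m_2}y_3^{m_3}\ne0$. We call this a *fold*.

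The function $\log(m_2e^{t_2}+m_3e^{t_3})-t_1$ is convex, so the other side of the wall is convex. In both cases, the geodesic curvatures of the edge in the two cells have sum $\le0$.

**Vertices.** We check that each link has girth at least $2\pi$; compare [LP1, §7]. At a vertex with $\alpha_1=\alpha_2$, the ratio $\alpha_1/\alpha_3$ is an integer. Case 1 of §3 identifies the link with the spherical building of $\mathrm{GL}(W)$, whose girth is $2\pi$.

For $\alpha_1>\alpha_2$, use the description in Case 3. Evaluating degrees on the polynomials $c$ and $x_1-\sigma$ shows that there are no identifications other than those listed there. Removing the points $u_\sigma$ from the link leaves a tree, namely the $\Lambda_c$ joined at $u_\infty$.

In logarithmic coordinates, $[c,\sigma,\lambda]$ has tangent vector $(-s,-1,0)$ modulo $(1,1,1)$, where $s=\lambda\deg c/\alpha_1$. Its angle $\theta(s)$ with $u_\sigma$ satisfies
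$$\cos\theta(s)=\frac{2s-1}{2\sqrt{s^2-s+1}}.$$
Thus $\theta$ decreases, $\theta(1)=\pi/3$, and $\theta(s)+\theta(1-s)=\pi$.

Cut an embedded cycle at the points $u_\sigma$. An arc through $u_\infty$ has length $2\pi$. Any other arc joins distinct points $u_\sigma,u_{\sigma'}$ within one $\Lambda_c$. It has length $2\theta(s_c)$, where
$$s_c=\operatorname{ord}_c(\sigma-\sigma')\deg c/\alpha_1\le1.$$
So three or more arcs have total length $\ge2\pi$. If there are exactly two, they use distinct $c,c'$. Then $s_c+s_{c'}\le1$, and the total is again $\ge2\pi$.

**Proof of Theorem B(3).** By [BB, Theorem 7.1], these edge and link conditions make every finite subcomplex locally CAT(0).

Join four points of $X$ pairwise by polygonal paths whose lengths are within $\varepsilon$ of the distances. This graph is null-homotopic in some finite connected subcomplex. Lift it to the CAT(0) universal cover of that subcomplex. The six distances change by at most $\varepsilon$. Thus the complete length space $X$ is a 4-point limit of CAT(0) spaces, and it is CAT(0) by [BH, II.3.9]. ∎

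Each geodesic segment in $X$ is a finite union of straight segments in chambers. The proof of this in [LP2, Lemma 3.3] uses only the CAT(0) property and characteristic-free facts from [LP1, §5].

A compact subset of $X$ meets only countably many cells, since distinct translates of a compact piece of an open cell are uniformly separated. In particular, $X$ has geometric dimension 2.

## 6. Free subgroups from random walks

We prove two local criteria for a word to be nontrivial. The first applies when degrees grow quickly, the second when they grow slowly. We regard birational maps as automorphisms of $k(x_1,x_2,x_3)$.

**Lemma 6.1.** *Let $b_1,\dots,b_r\in\mathrm{Bir}(\mathbb P^3)$, with $r\ge2$. Suppose that $\deg b_i^{\pm1}\le D$ and $\deg(b_ib_{i+1})\ge10D^{3/2}$ for all $i$. Then $b_1\cdots b_r\ne1$.*

*Proof.* We may assume $k$ algebraically closed. Put $g_i=b_1\cdots b_i$. Resolve all the maps $(1:g_ix_1:g_ix_2:g_ix_3)$ on one normal projective model, and let $L_i$ be the pulled-back hyperplane classes. They are nef, and $L_iL_j^2=\deg(g_j^{-1}g_i)$. Also $DL_i-L_{i+1}$ is effective, so $L_{i+1}L_iL_{i-1}\le D^2$.

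For $M=L_{i+1}+DL_{i-1}$, it follows that
$$M^3\ge3D^2L_{i+1}L_{i-1}^2\ge30D^{7/2},\qquad M^2L_i\le D+2D^3+D^3\le4D^3.$$
Siu's criterion says that, for nef classes on a threefold, $M-M'$ is big if $M^3>3M^2M'$. See [Laz, Theorem 2.2.15], and [Cu] for arbitrary fields. Hence $M-2\sqrt D\,L_i$ is big.

Intersect this class with $L_0^2$, and write $d_i=\deg g_i$. We obtain
$$d_{i+1}-\sqrt D\,d_i\ge\sqrt D\,(d_i-\sqrt D\,d_{i-1}).$$
Since $d_0=1$ and $d_1\ge d_2/D\ge10\sqrt D$, the $d_i$ increase strictly. ∎

For nonconstant $P$ and $\nu\in X$, put $\psi_P(\nu)=\log\nu(P)$. This function is convex and 1-Lipschitz on each apartment. So
$$\omega(a,b)=\sup_P|\psi_P(a)-\psi_P(b)|$$
is a $T$-invariant pseudometric with $\omega\le d_X$. If $o\in X$ is the ordinary degree, then
$$\omega(o,go)\le\log\max\{\deg g,\deg g^{-1}\}.\tag{6.1}$$

Suppose that a geodesic crosses a fold transversally, at angle $\theta$ with the normal, at a point where the wall has curvature $\kappa\ge0$. Put $J=2\kappa/\cos\theta$.

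**Lemma 6.2.** *Along a geodesic that avoids vertices and is transverse to edges, $\psi_P$ is convex except at folds. At a fold its derivative drops by at most $J$.*

*Proof.* Away from folds, the geodesic is locally straight in an apartment. At a fold, use the notation of §5 and put $s=m_2\alpha_2/\alpha_1$.

The gradient of $\log(m_2e^{t_2}+m_3e^{t_3})-t_1$ is $\mathbf n=(-1,s,1-s)$. Its Hessian on a unit tangent vector $v$ of the wall is $s(1-s)(v_2-v_3)^2$. Here $v_1$ lies between $v_2$ and $v_3$, and $\sum v_i=0$, so $|v_2-v_3|\ge1$. Hence $\kappa\ge s(1-s)/\|\mathbf n\|$.

Grade $R$ by $\mathbb Z^2$, giving $y_1,y_2,y_3$ the degrees $(m_2,m_3),(1,0),(0,1)$. On both cells, $\psi_P$ is the maximum of the functions attached to the nonconstant homogeneous pieces of $P$. So we may assume $P$ homogeneous. Over $\bar k$ it is then a product of factors $y_2$, $y_3$ and $y_1-aM$.

For each factor, add the derivatives of its logarithmic degree along $\mathbf n$ in the two cells. For $y_1$ and $y_1-M$ the sum is
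$$-1+s^2+(1-s)^2=-2s(1-s).$$
For the other factors it is nonnegative. For $P$ it is a convex combination of these sums. The tangential derivatives agree, so the drop is at most $2\kappa\cos\theta\le J$. ∎

**Lemma 6.3.** *There is $\varepsilon>0$ with the following property. Suppose that $L\ge1$ and*
$$d_X(a,a_\pm)\le(1+\varepsilon)L,\qquad d_X(a_-,a_+)\ge2(1-\varepsilon)L,\qquad\omega(a_-,a)\le\varepsilon L.$$
*Then $d_X(z,a)<\max_\pm d_X(z,a_\pm)$ for every $z\in X$.*

*Proof.* Suppose that $z$ violates the conclusion. Let $\gamma$ be the unit-speed geodesic from $a$ to $z$. Its length is at least $(1-\varepsilon)L$. All implied constants below are absolute, and $\varepsilon$ is small.

*Step 1: an almost flat triangle.* By the CAT(0) inequality, the functions $g_\pm(t)=d_X(a_\pm,\gamma(t))^2-t^2$ are convex. They are $\le0$ at the far endpoint, so $g_\pm\le(1+\varepsilon)^2L^2$ throughout.

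The midpoint $m$ of $[a_-,a_+]$ satisfies $d_X(m,a)\le2\sqrt\varepsilon L$. For $0\le t\le L/2$, the CAT(0) inequality gives
$$g_-(t)+g_+(t)\ge2d_X(m,\gamma(t))^2-2t^2+\tfrac12d_X(a_-,a_+)^2\ge\big(2-O(\sqrt\varepsilon)\big)L^2.$$
Thus $g_-=(1+O(\sqrt\varepsilon))L^2$ on $[0,L/2]$.

By convexity, $g_-'=O(\sqrt\varepsilon L)$ on $I=[L/100,L/50]$. Hence $g_-$ has a second-order expansion with $g_-''=O(\sqrt\varepsilon)$ on a subset of $I$ of positive measure. The function $f(t)=d_X(a_-,\gamma(t))$ satisfies $0.99L\le f\le1.01L$ and $|f'|\le\frac12$ on $I$.

*Step 2: generic geodesics.* The geodesics $[a_-,\gamma(t)]$, $t\in I$, fill a compact set, so they meet only countably many cells. Let $v$ be the last vertex on such a geodesic, or $v=a_-$ if there is none.

After $v$, the geodesic is a billiard trajectory. It is straight in apartments. At a fold, once the two cells are superposed, it reflects off the convex side of the wall. It is determined by its length and its *data*: the point $v$, the initial direction, and the sequence of cells visited. Distinct $t,t'\in I$ have distinct data, since otherwise $|f(t)-f(t')|=|t-t'|$.

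While the crossings are transverse, nearby trajectories from $v$ through the same cells form a wave front. Its radius of curvature $w$ is $0$ at $v$ and grows at unit speed. At a fold, $1/w$ increases by $J$. This is the mirror equation for dispersing billiards [ChM, Chapter 3].

In particular, the trajectories never focus. So for fixed $v$ and a fixed sequence of cells, the initial directions that give a first tangency to a curved edge are isolated. Only countably many directions start tangent to an edge. Hence $[v,\gamma(t)]$ is transverse to the edges for all but countably many $t$.

Discard countably many more values, so that $\gamma$ is straight in a single cell near $t$, and $t$ is not isolated among the parameters with the same $v$ and the same sequence of cells. On those parameters, $f-d_X(a_-,v)$ agrees with the smooth arrival time of the wave front. Therefore $f''=(1-f'^2)/w$ for almost every $t$, where $w$ is evaluated at $\gamma(t)$. Equivalently,
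$$g_-''=2(1-f'^2)(f/w-1).$$
By Step 1, we can fix such a $t$ with $f-w=O(\sqrt\varepsilon L)$.

*Step 3: degrees grow.* Parametrise $[v,\gamma(t)]$ by the distance $s$ from $a_-$. The function $s-w(s)$ is nonnegative and nondecreasing, so it is $O(\sqrt\varepsilon L)$ throughout. Thus $d_X(a_-,v)<L/100$, and $w\ge L/200$ for $s\ge L/100$.

At a fold where $w$ drops from $w^-$ to $w^+$, we have $J=(w^--w^+)/(w^-w^+)$. So the folds with $s\ge L/100$ satisfy $\sum J=O(\sqrt\varepsilon)$.

Choose a point $b$ of this geodesic in an open 2-cell, with $L/100\le s\le L/50$. Some component of the unit tangent vector at $b$ is at least $1/\sqrt6$. Let $P$ be the corresponding coordinate. Lemma 6.2 gives
$$\omega(b,\gamma(t))\ge\big(1/\sqrt6-O(\sqrt\varepsilon)\big)\,0.9L>L/3.$$
But $\omega(b,\gamma(t))\le d_X(b,a_-)+\omega(a_-,a)+t\le L/25+\varepsilon L$, a contradiction. ∎

**Proposition 6.4.** *Let $G\le T$ contain no $F_2$. Then every symmetric, finitely supported random walk $(g_n)$ on $G$ has zero drift: $\lim\frac1n\mathbb E\,d_X(o,g_no)=0$.*

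*Proof of Theorem C and Proposition 6.4.* By Kingman's theorem, $\frac1n\log\deg g_n$ converges almost surely and in mean to a constant $\chi$.

Let $a_1,\dots,a_4$ be independent copies of $g_n$. For $i\ne j$, each $a_i^{\pm1}a_j^{\pm1}$ has the law of $g_{2n}$. A nontrivial reduced word in $a_1a_2$ and $a_3a_4$ expands as $b_1\cdots b_r$, with $r\ge2$, where each letter is some $a_i^{\pm1}$ and consecutive letters have different indices.

Suppose $\chi>0$. With probability tending to 1, the finitely many possible letters and consecutive pairs satisfy Lemma 6.1 with $D=e^{1.1\chi n}$. Then $a_1a_2$ and $a_3a_4$ generate $F_2$. This proves Theorem C.

For the proposition, we now know that $\chi=0$. Suppose that the drift $\lambda$ is positive, and put $L=\lambda n$. Write $o_i=b_1\cdots b_io$. By Kingman's theorem and (6.1), with probability tending to 1, all triples $o_{i-1},o_i,o_{i+1}$ of all such words satisfy the hypotheses of Lemma 6.3. If $o_r=o$, then $d_X(o,o_i)$ attains its maximum at an interior index, contrary to that lemma. So again $G$ contains $F_2$, a contradiction. ∎

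## 7. Proof of Theorem A

Write $G^{(i)}$ for the derived series of $G$. A finite subset of $G^{(i)}$ lies in $\Gamma^{(i)}$ for some finitely generated $\Gamma\le G$. We use two known results.

**Trees.** A finitely generated group without $F_2$ that acts on an $\mathbb R$-tree preserves a point, an end or a line [CuM]. Consequently, if any group $G$ without $F_2$ acts on an $\mathbb R$-tree, every finite subset of $G^{(2)}$ has a common fixed point.

**Izeki's theorem [Iz].** Let a countable group act on a complete CAT(0) space of finite telescopic dimension. Suppose that some symmetric generating measure with finite second moment has zero drift. Then the group fixes a point at infinity or preserves a flat subspace, possibly a point.

Ultralimits of CAT(0) spaces of geometric dimension $\le2$ have geometric dimension $\le2$ [CL, §2.1]. So Izeki's theorem applies to $X$.

The next lemma is modelled on the treatment of parabolic elements in [LP2, §9].

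**Lemma 7.1.** *There is $\varepsilon_0>0$ such that, for each $z\in X$, the elements moving $z$ by less than $\varepsilon_0$ generate a group conjugate into $A$, $B'$ or $C$.*

*Proof.* We may assume that $z$ lies in the standard chamber. Let $\Omega$ be the $\varepsilon_0$-ball about $z$ in that chamber. Following the chambers along $[z,gz]$ writes each such $g$ as a product of elements of stabilisers of points of $\Omega$.

If $\Omega$ misses the wall $\alpha_1=\alpha_2$, these stabilisers lie in $B'$. If it misses $\alpha_2=\alpha_3$, they lie in $C$. If it meets both and $\varepsilon_0$ is small, then $\alpha_1<2\alpha_3$ on $\Omega$, and they lie in $A$. ∎

**Lemma 7.2.** *If $G\le T$ contains no $F_2$, every finitely generated subgroup of $G^{(3)}$ is conjugate into $A$, $B'$ or $C$.*

*Proof.* We may assume $G$ finitely generated. Apply Proposition 6.4 and Izeki's theorem. If $G$ preserves a flat, that flat has dimension $\le2$, so $G^{(3)}$ fixes it pointwise and Lemma 7.1 applies.

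Otherwise $G$ fixes a point $\zeta$ at infinity. Let $b$ be a Busemann function for $\zeta$, and parametrise rays to $\zeta$ so that $b(r(t))=-t$. Give these rays the pseudometric $\lim_td_X(r(t),r'(t))$. The associated complete metric space $X_\zeta$ is the transverse space. It is CAT(0), and $G$ acts on it by isometries [Ca, §4].

Consider an ultralimit of $X$ with base points going to infinity along one ray to $\zeta$. The rays become parallel lines $s\mapsto(r(n+s))_n$, whose mutual distances are given by the pseudometric. By [BH, II.2.14], the ultralimit contains $\mathbb R\times X_\zeta$. So $X_\zeta$ has geometric dimension $\le1$, and is an $\mathbb R$-tree.

A finite subset of $G^{(2)}$ therefore fixes a point of $X_\zeta$. It also preserves $b$. So it moves $r(t)$ by less than $\varepsilon_0$, for a suitable ray $r$ and large $t$. Apply Lemma 7.1. ∎

From now on $k$ is as in Theorem A(2), and "bounded" means bounded in terms of $k$.

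**Lemma 7.3.** *A finitely generated subgroup $\Gamma\le\mathrm{GL}_3(k(t))$ without $F_2$ has a solvable subgroup of bounded index and bounded derived length.*

*Proof.* By Tits' theorem [Ti] and the Lie–Kolchin theorem, $\Gamma$ has a normal subgroup of finite index that is triangularisable over the algebraic closure. The kernel of the action of $\Gamma$ on its composition factors is unipotent. So it suffices to treat the image on each factor $W$.

Since $\dim W\le3$, Clifford's theorem shows that this image is either monomial or finite modulo scalars. A monomial image is solvable of derived length $\le3$. In the other case, Jordan's theorem suffices in characteristic zero.

In characteristic $p$, the ratios of eigenvalues on $W$ are then roots of unity of degree $\le6$ over $k(t)$. They have degree $\le6$ over the finite field $k\cap\overline{\mathbb F}_p$, so they lie in a fixed finite set. The preimage in $\mathrm{SL}(W)$ of the projective image is thus an irreducible group with boundedly many traces. By Burnside's theorem, an irreducible group of degree $\le3$ with $m$ traces has order at most $m^9$. ∎

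**Proof of (2).** Let $G\le T$ contain no $F_2$, and let $\Gamma\le G^{(7)}$ be finitely generated. Then $\Gamma\le\Gamma_1^{(4)}$ for some finitely generated $\Gamma_1\le G^{(3)}$. By Lemma 7.2, we may assume that $\Gamma_1$ lies in $A$, $B'$ or $C$. These groups have the following structure.

- $A$ maps to $\mathrm{GL}_3(k)$ with abelian kernel.
- $B'$ maps to $\mathrm{Aut}(\mathbb A^2_k)$ with metabelian kernel.
- $C^{(2)}$ fixes $x_3$, so it embeds in $\mathrm{Aut}(\mathbb A^2_{k(t)})$.

In the last two cases, apply the result on trees to the Jung–van der Kulk tree. The image of $\Gamma$ in the plane group is conjugate into the affine or the triangular group. So in every case $\Gamma$ maps to $\mathrm{GL}_3(k(t))$ with solvable kernel of derived length $\le5$. By Lemma 7.3, $\Gamma$ has a solvable subgroup of bounded index and bounded derived length.

By Sabok's compactness argument [LP2, Lemma 12.2 and the proof of Corollary 12.3], the same holds for $G^{(7)}$ itself. Its largest normal solvable subgroup $G_1$ therefore has bounded index and bounded derived length, and is normal in $G$.

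Let $G_0$ be the centraliser in $G$ of the finite group $G^{(7)}/G_1$. It has bounded index. The image of $G_0^{(7)}$ in $G^{(7)}/G_1$ is central, so $G_0^{(8)}\le G_1$. Thus $G_0$ is solvable of bounded derived length.

**Proof of (1).** A finitely generated subgroup lies in $\mathrm{Tame}(k_0^3)$ for some finitely generated field $k_0$. Part (2) applies to $k_0$.

**Proof of (3).** If $k_1=k\cap\overline{\mathbb F}_p$ is infinite, then $\mathrm{SL}_2(k_1)\le T$ is locally finite and has the infinite simple quotient $\mathrm{PSL}_2(k_1)$. ∎
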